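\documentclass[aps,prb,onecolumn,10pt]{revtex4-1}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\begin{document}

\title{Quenched bond disorder enforces criticality in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bond disorder removes the latent heat of a two-dimensional first-order transition. Simulations of the three-color Ashkin-Teller model indicate that a critical point takes its place. We prove that it does: a correlation length, defined through the statistical dependence of distant regions, diverges at every boundary point of the paramagnetic phase. The result holds for any number of colors, all ferromagnetic couplings, and any nonzero strength of bounded disorder, including binary disorder. It also holds for every nearest-neighbor model with a freely acting finite symmetry group and generic symmetric bond disorder, whether frustrated or not. Neither duality nor a cluster representation is used. We do not determine the universality class.
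\end{abstract}
\maketitle

\section{Introduction}

Real materials contain frozen impurities, and these can change the nature of a phase transition. For continuous transitions, the Harris criterion~\cite{harris} predicts when they matter. Chayes, Chayes, Fisher and Spencer~\cite{ccfs} proved that a finite-size correlation length of a disordered system in $D$ dimensions obeys $\nu\ge 2/D$.

For first-order transitions, Imry and Wortis~\cite{iw} argued that bond disorder causes rounding. Hui and Berker~\cite{hb} predicted that in two dimensions a symmetry-breaking transition then becomes second order. Aizenman and Wehr~\cite{aw} proved that the density conjugate to the disorder is continuous. Quantitative versions are known for spatial averages in general models~\cite{dhp} and for the rounding length of the Potts model~\cite{susun}.

These theorems do not say that any length diverges. To our knowledge, the closest rigorous result is that of Chayes and Shtengel~\cite{cs}. They showed that the random-bond Potts model has infinite susceptibility and zero magnetization at a self-dual point. Their proof needs duality and a positively correlated cluster representation. The three-color Ashkin-Teller (AT) model is not self-dual, and its usual cluster weights become negative on weak bonds.

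For that model, Bellafard, Chakravarty, Troyer and Katzgraber~\cite{bctk} found numerical evidence of emergent criticality, with varying exponents and $\nu<1$. Later simulations~\cite{zhu} found Ising behavior with logarithmic corrections, as predicted by Cardy~\cite{cardy}. Scattering theory suggests a line of fixed points~\cite{md}. The exponents are thus disputed, and none of these works proves that the critical point exists.

Here we prove its existence, for the AT model and for a large class of models that have no correlation inequalities. The main step shows that if the symmetric equilibrium state has a finite correlation length, then no boundary condition can influence the bulk. The latter property survives small changes of the couplings, so a phase with bounded correlation length cannot end.

Section~\ref{model} defines the models and the correlation length. Section~\ref{method} collects three tools. Section~\ref{results} states and proves the theorem, and Section~\ref{conclusion} discusses its scope.

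\section{The Model}\label{model}

Each site $x\in\mathbb Z^2$ carries a spin $\sigma_x$ in a finite set $S$. Each nearest-neighbor bond $e=(x,y)$, directed right or up, carries a random variable $\eta_e$. These variables are independent and identically distributed, with compact support $\Sigma$, and $\E$ is their average. The Boltzmann weight is $\exp\sum_eU_e(\sigma_x,\sigma_y)$. It is invariant under a finite group $G$ and depends on a parameter $\lambda$. We treat two families.

\emph{(AT) The $N$-color model.} Here $S=G=\{\pm1\}^N$. With $t_e^\alpha=\sigma_x^\alpha\sigma_y^\alpha$,
\begin{equation}
U_e=(J+\Delta\eta_e)\sum_\alpha t_e^\alpha+g\sum_{\alpha\ne\beta}t_e^\alpha t_e^\beta .
\end{equation}
The support $\Sigma\subset[-\frac12,\frac12]$ has at least two points. The parameter $\lambda=(J,g,\Delta)$ ranges over $\Delta>0$, $J\ge\Delta/2$, $g\ge0$. Reference~\cite{bctk} is the case $N=3$, $\eta_e=\pm\frac12$.

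\emph{(GD) Generic disorder.} Here $G$ acts freely on $S$: only the identity fixes a spin value. Let $f$ be the vector of indicator functions of the orbits of $G$ on $S\times S$, and set
\begin{equation}
U_e=(u+\Delta\eta_e)\cdot f(\sigma_x,\sigma_y).
\end{equation}
The vector $u$ is arbitrary, $\Delta>0$, and $\lambda=(u,\Delta)$. We require that $\Sigma$ have nonempty interior. Adding an independent random constant to $U_e$ changes nothing, so this is needed only modulo constants. Examples are Ising models with random couplings of both signs, and $\mathbb Z_q$ models with random chiral couplings.

Distances $d$ are in the maximum norm, $\Lambda_n(x)=x+[-n,n]^2$, and $\Lambda_n=\Lambda_n(0)$. We write $\gamma_V^\zeta$ for the Gibbs measure in $V$ with boundary spins $\zeta$, and $\|\cdot\|_A$ for the total variation distance between marginals on $A$. Let $|U_e|\le K$ and $\kappa=8K+\ln|S|$. Every configuration on a set $Y$ has probability at least $e^{-\kappa|Y|}$, whatever is given outside $Y$. We call this \emph{finite energy}.

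A state $\mu$ assigns an infinite-volume Gibbs measure, measurably, to almost every $\eta$. For a finite bond set $E$ put $U_E=\sum_{e\in E}U_e$. Switching these bonds off gives the measure
\[
\mu^E=\mu(\,\cdot\,e^{-U_E})/\mu(e^{-U_E}).
\]
We call $\mu$ \emph{admissible} if it is $G$-invariant and translation covariant, and if $\mu^E$ does not depend on $\eta_E$ for any $E$. The last two are the covariance conditions of Ref.~\cite{aw}. A Gibbs measure that is almost surely unique is admissible.

For (AT) we use the Griffiths-Ginibre inequality~\cite{ginibre}. It says that if two systems of Ising spins have multispin couplings $|J'_B|\le J_B$, then $\langle\tau\rangle'\le\langle\tau\rangle$ for every product $\tau$ of spins. Hence $\gamma^\zeta_{\Lambda_r}(\tau)\le\gamma^+_{\Lambda_r}(\tau)$, and the right side decreases to a limit as $r\to\infty$. Averaging this limit over $G$ gives an admissible state $\mu^+$.

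The correlation between disjoint finite sets $A$ and $B$ is measured by
\[
\mathcal C(A,B)=\int\mu(d\sigma)\,\|\mu(\cdot\,|\sigma_B)-\mu\|_A .
\]
This is the distance between their joint law and the product of their marginals. We define the \emph{correlation length} $\xi(\lambda)$ as the infimum of all $\xi\ge1$ for which some admissible state satisfies
\begin{equation}\label{mix}
\E\,\mathcal C(A,B)\le\xi\sum_{x\in A}e^{-d(x,B)/\xi}\qquad\text{for all }A,B.
\end{equation}
The \emph{paramagnetic phase} is $\mathcal P=\{\lambda:\xi(\lambda)<\infty\}$.

The length $\xi$ is a bulk property of a single state, and no boundary condition enters its definition. It therefore distinguishes first-order from critical behavior. In the pure Potts model with large $q$, contour expansions~\cite{lmmrs} keep it bounded up to and including the transition.

\section{Analytical Method}\label{method}

Constants $C,c>0$ may change from line to line.

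\subsection{Free-energy fluctuations}

For a finite set of sites $V$, let $E(V)$ be the bonds directed out of the sites of $V$, and let $\eta_V$ be their couplings. The first tool is the central limit argument of Aizenman and Wehr~\cite{aw}, in the form we need.

\begin{lemma}\label{aw}
Let $D_V(\eta_V)$ be a translation covariant family with $D_\emptyset=0$ and $\E(D_{V'}|\eta_V)=D_V$ for $V\subset V'$. If $|D_{V\cup\{x\}}-D_V|\le C$ and $|D_{\Lambda_n}|\le Cn$ for $n\ge1$, then every $D_V$ vanishes.
\end{lemma}

\begin{proof}
Order the sites lexicographically. As $V$ increases to the set of sites before $x$, the differences $D_{V\cup\{x\}}-D_V$ form a bounded martingale. Their limits $y_x$ form a stationary field.

Revealing $\eta_{\Lambda_n}$ site by site writes $D_{\Lambda_n}$ as a sum of bounded martingale increments $y_{n,x}=\E(y_x|\eta_{\Lambda_n})$. The $L^2$ norm of $y_{n,x}-y_x$ tends to zero as $d(x,\Lambda_n^c)\to\infty$. By the ergodic theorem, $|\Lambda_n|^{-1}\sum_xy_{n,x}^2\to s^2=\E y_0^2$ in $L^1$.

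Under these conditions the martingale central limit theorem (Theorem 3.2 of Ref.~\cite{hh}) shows that $D_{\Lambda_n}/|\Lambda_n|^{1/2}$ converges in law to a Gaussian of variance $s^2$. This ratio is bounded, so $s=0$ and all increments vanish.
\end{proof}

\subsection{Comparing measures on a contour}

Fix $0<\delta<\frac12$ and an integer $k\ge2/\delta$, and put $\theta=1/(2k+1)$. Let $Y$ be a union of at most six sides of one rectangle or of two distant rectangles, with all sides longer than $4k+4$.

We \emph{cover} $Y$ by as many boxes $B_i=\Lambda_k(x_i)$ as fit, with centers on $Y$ spaced $2k+2$ apart and at least $2k+2$ from the corners. No bond touches two boxes, and there are at most $\theta|Y|$ boxes. Put $X_i=Y\cap\Lambda_{(1-\delta)k}(x_i)$ and $X=\bigcup_iX_i$. Then
\begin{equation}\label{gap}
|Y\setminus X|\le2\delta|Y|+Ck .
\end{equation}
Let $T_i(\sigma,\sigma')=\|\gamma_{B_i}^\sigma-\gamma_{B_i}^{\sigma'}\|_{X_i}$, and let $H_Y$ denote the relative entropy of marginals on $Y$.

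\begin{lemma}\label{cover}
If $p$ and $q$ obey the Gibbs conditions in the boxes and on $Y$, then
\begin{align}
H_Y(p|q)&\le\kappa|Y\setminus X|+(1+\kappa/\theta)\sum_i(p\otimes q)(T_i),\label{kl}\\
\sum_{\sigma_Y}p(\sigma_Y)^{1+\theta}q(\sigma_Y)^{-\theta}&\le\Xi:=e^{\theta\kappa|Y\setminus X|}\prod_i\big(1+e^\kappa\max T_i\big).\label{renyi}
\end{align}
\end{lemma}

\begin{proof}
Condition on $\sigma_X$. By finite energy, the sites of $Y\setminus X$ contribute at most the first term of (\ref{kl}) and the first factor of (\ref{renyi}).

On $X$, both measures are mixtures of products of the laws $\gamma_{B_i}^\sigma$, and both left sides are jointly convex in $(p,q)$. So it suffices to treat one box with two fixed boundary conditions. Since $|X_i|\le1/\theta$, the ratio $t$ of the two probabilities of a configuration is at most $e^{\kappa/\theta}$. For $t\ge1$,
\[
t\ln t\le(t-1)(1+\ln t),\qquad t(t^\theta-1)\le t^\theta(t-1).
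\]
Terms with $t<1$ contribute negatively to both sums. Summing gives $(1+\kappa/\theta)T_i$ and $1+e^\kappa T_i$, respectively.
\end{proof}

\subsection{A finite-size criterion}

The third tool is a block version of disagreement percolation~\cite{bm}, following van den Berg~\cite{berg}. Tile the lattice by $L\times L$ squares. Given a square $Q$, freeze any subset of its eight neighbors, and let $V$ be the union of $Q$ and the remaining neighbors. Define
\[
\Theta_L(Q)=\max\|\gamma_V^\zeta-\gamma_V^{\zeta'}\|_Q .
\]
The maximum is over the frozen subset and over all $\zeta,\zeta'$ that agree on the frozen squares.

\begin{lemma}\label{fs}
If $\E\Theta_L<2^{-80}$, then for all finite $A\subset V$,
\begin{equation}\label{wm}
\E\max_{\zeta,\zeta'}\|\gamma_V^\zeta-\gamma_V^{\zeta'}\|_A\le18\sum_{x\in A}2^{-d(x,V^c)/2L}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V'$ be the union of the squares contained in $V$. It suffices to couple two copies in $V'$ with arbitrary boundary conditions. Call all squares outside $V'$ bad, and measure distances between squares in units of $L$.

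While some unsampled square $Q$ is at distance exactly $2$ from the bad set, sample it in both copies by an optimal coupling of the conditional laws. Call it bad if the samples differ. No neighbor of $Q$ is bad, so the copies agree on its sampled neighbors. The conditional probability that $Q$ turns bad is therefore at most $\Theta_L(Q)$.

When this procedure stops, the unsampled squares at distance at least $3$ from the bad set are surrounded by squares on which the copies agree. Sample them identically.

A disagreement at $x$ now requires a chain of $m=\lceil d(x,V^c)/2L\rceil-1$ distinct bad squares in $V'$. The chain starts within distance $1$ of the square of $x$ and has steps of length $2$. There are at most $9\cdot16^m$ such chains.

Given $\eta$, a chain is bad with probability at most $\prod\Theta_L(Q)$, whatever the boundary conditions. At least $m/16$ of its squares have the same position modulo $4$, and their factors are independent. The average of the product is thus at most $2^{-5m}$. Summing over chains and over $x$ gives (\ref{wm}).
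\end{proof}

Inequality (\ref{wm}) makes the Gibbs measure almost surely unique. Taking $V=\Lambda_n\setminus B$ with $n\to\infty$ gives (\ref{mix}), so $\xi\le CL$. The criterion holds with $L=1$ when $K$ is small, so $\mathcal P$ contains all sufficiently weak couplings.

\section{Results}\label{results}

\begin{theorem}
Consider the family (AT) or (GD), with open sets and boundaries taken in its parameter domain.

(i) If $\xi(\lambda)<\infty$, then (\ref{wm}) holds, with one value of $L$, throughout a neighborhood of $\lambda$. In particular, $\mathcal P$ is open and the Gibbs measure is almost surely unique in $\mathcal P$.

(ii) Every boundary point $\lambda_c$ of $\mathcal P$ is critical:
\[
\xi(\lambda_c)=\infty,\qquad\lim_{\lambda\to\lambda_c}\xi(\lambda)=\infty,
\]
and at $\lambda_c$ we have $\E\Theta_L\ge2^{-80}$ for every $L$.
\end{theorem}

Consequently, on any continuous path from weak coupling to a point with broken symmetry, $\xi$ diverges at or before the onset of order. For (AT), the Griffiths-Ginibre inequality gives order as soon as $J-\Delta/2$ exceeds the critical coupling of the pure Ising model.

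\subsection{Bulk averages do not depend on the boundary}

We first extend the rounding theorem to all symmetric observables, including those that depend on the disorder.

\begin{lemma}\label{bulk}
Let $\mu$ be admissible. Let $F(\eta,\sigma)$ be bounded, measurable, $G$-invariant in $\sigma$, and dependent on finitely many couplings and spins. With $F_x$ its translates,
\begin{equation}\label{avg}
\limsup_{L\to\infty}\E\max_\zeta\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\gamma^\zeta_{\Lambda_L}(F_x)\le\E\mu(F).
\end{equation}
\end{lemma}

\begin{proof}
For (AT) it suffices to treat $\mu=\mu^+$. Indeed, any admissible $\mu$ is a mixture of the $\gamma^\zeta_{\Lambda_L}$, so applying that case to $\pm F$ gives $\E\mu(F)=\E\mu^+(F)$.

\emph{Step 1: a perturbed torus.} Put $h=L^{-1/2}$. Let $\Gamma_L$ be the measure on the periodic box $\Lambda_L$ with weight $\exp(\sum U_e+h\sum F_x)$, and let $Z_L(h)$ be its partition function. Changing boundary conditions changes a logarithmic partition function by $O(L)$. By convexity in $h$,
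\[
h\sum_x\gamma^\zeta_{\Lambda_L}(F_x)\le\ln\frac{Z_L(h)}{Z_L(0)}+CL\le h\sum_x\Gamma_L(F_x)+CL .
\]
The left side of (\ref{avg}) is therefore at most $\limsup\E\Gamma_L(F)$. It remains to show that local marginals of $\Gamma_L$ converge in probability to those of $\mu$.

\emph{Step 2: free energies.} Put $P_V=\ln\mu^{E(V)}(e^{U_{E(V)}})$ and
\[
\Phi_V=\E(P_V|\eta_V)-\E P_V,\qquad\Phi_V^L=\E(\ln Z_L(h)|\eta_V)-\E\ln Z_L(h).
\]
For $V\subset V'$, the difference
\[
P_{V'}-P_V=\ln\mu^{E(V')}(e^{U_{E(V')\setminus E(V)}})
\]
does not depend on $\eta_V$. So $\Phi$ has the consistency property of Lemma~\ref{aw}, as does $\Phi^L$ inside the torus. Both are translation covariant and have bounded increments.

Let $Z_n^0$ be the partition function of $\Lambda_{n-1}$ with free boundary. Cutting $O(n)$ bonds shows that $\Phi_{\Lambda_n}$ and $\Phi^L_{\Lambda_n}$ both equal $\ln Z_n^0-\E\ln Z_n^0+O(n+hn^2)$. Every weak $L^2$ limit point of the family $\Phi^L-\Phi$ thus satisfies Lemma~\ref{aw}. Hence $\Phi^L_V\to\Phi_V$ weakly for every $V$.

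\emph{Step 3: an identity for the limit.} Fix $E=E(\Lambda_n)$. Let $B$ be the set of its endpoints and $\eta'$ the couplings outside $E$. Let $\pi$ be the marginal of $\mu^E$ on $B$. Let $\pi_L$ be the marginal of $\Gamma_L$ after removing $U_E$ and the finitely many $F_x$ that involve $\eta_E$. Both are $G$-invariant functions of $\eta'$ alone, and both have finite energy.

Pass to any subsequence along which $(\eta',\pi_L)$ converges in law, say to $(\eta',\hat\pi)$. Write $w_a$ for $e^{U_E}$ evaluated at $\eta_E=a$. Up to a function of $\eta'$,
\[
\ln Z_L(h)=\ln\pi_L(w_{\eta_E})+O(h).
\]
Likewise, $P_{V'}$ equals $\ln\pi(w_{\eta_E})$ up to a function of $\eta'$, for every $V'\supset\Lambda_n$.

Test the convergence in Step 2 against products $\chi(\eta_E)\psi(\eta')$, where $\chi$ is bounded with mean zero and $\psi$ is local and continuous. This shows that, almost surely, the continuous function
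\begin{equation}\label{psi}
\Psi(a)=\E\big(\ln\hat\pi(w_a)\,\big|\,\eta'\big)-\ln\pi(w_a)
\end{equation}
is constant on $\Sigma^E$. We now deduce that $\hat\pi=\pi$.

\emph{Step 4 for (GD).} The function $\Psi$ is real analytic on the whole space of $a$, and $\Sigma^E$ has interior. So $\Psi$ is constant everywhere. The constant is zero, because $w_a=1$ for a suitable $a$.

Given $s\in S^B$, choose $a$ so that each $U_e$ is $0$ on the orbit of $(s_x,s_y)$ and $-t$ elsewhere. The graph $E$ is connected and $G$ acts freely. So as $t\to\infty$, $w_a$ tends to the indicator of the orbit $Gs$, and
\[
\E\big(\ln\hat\pi(Gs)\,\big|\,\eta'\big)=\ln\pi(Gs).
\]
Jensen's inequality gives $\E(\hat\pi(Gs)|\eta')\ge\pi(Gs)$. Both sides sum to one over the orbits, so equality holds. Strict concavity of the logarithm then gives $\hat\pi=\pi$.

\emph{Step 4 for (AT).} Here we use Lebowitz's idea~\cite{leb} that in a ferromagnet the energy determines the even correlations. Let all entries of $a$ equal $\max\Sigma$ and all entries of $b$ equal $\min\Sigma$. A subscript $b$ on a measure means reweighting by $w_b$. With $v=\Delta(\max\Sigma-\min\Sigma)>0$,
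\[
w_a/w_b=\prod_{e\in E}\prod_\alpha(\cosh v+t_e^\alpha\sinh v).
\]
Since $E$ is connected, every $G$-invariant spin product $\tau$ on $B$ occurs in this expansion with a positive coefficient.

The measure behind $\pi_{L,b}$ obeys the Gibbs conditions in $\Lambda_r$, with couplings $(b,\eta')$, up to a factor $e^{O(hr^2)}$. Thus $\pi_{L,b}(\tau)\le\gamma_{\Lambda_r}^+(\tau)+O(hr^2)$ for these couplings. Letting $L\to\infty$ and then $r\to\infty$ gives $\hat\pi_b(\tau)\le\pi_b(\tau)$.

On the other hand, $\Psi(a)=\Psi(b)$ says that
\[
\E\big(\ln\hat\pi_b(w_a/w_b)\,\big|\,\eta'\big)=\ln\pi_b(w_a/w_b).
\]
All the inequalities must therefore be equalities, so $\hat\pi=\pi$.

In both cases the limit is a function of $\eta'$ and is the same for all subsequences. Hence $\pi_L\to\pi$ in probability. Restoring the bonds in $E$ completes the proof.
\end{proof}

\subsection{Boundary influence on squares}

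In this subsection and the next, $\mu$ is an admissible state that satisfies (\ref{mix}).

\begin{lemma}\label{square}
For every $\delta\in(0,\frac12)$,
\[
T_\delta(n):=\E\max_{\zeta,\zeta'}\|\gamma_{\Lambda_n}^\zeta-\gamma_{\Lambda_n}^{\zeta'}\|_{\Lambda_{(1-\delta)n}}\longrightarrow0\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
Use covers with parameters $\delta'$ and $k$, and define
\[
\varphi_x(\sigma)=\|\gamma^\sigma_{\Lambda_k(x)}-\mu\|_{\Lambda_{(1-\delta')k}(x)}.
\]
This function is $G$-invariant. By (\ref{mix}),
\[
b_k:=\E\mu(\varphi_0)\le\xi(2k+1)^2e^{-\delta'k/\xi}.
\]
Replacing $\mu$ in $\varphi_0$ by its conditional mean given nearby couplings makes $\varphi_0$ local. The error is uniform in $\sigma$ and has arbitrarily small mean. So (\ref{avg}) applies to $\varphi_0$.

Write $\gamma=\gamma_{\Lambda_n}^\zeta$, $r_0=\lceil(1-\delta/2)n\rceil$ and $H=H_{\Lambda_{r_0}}(\gamma|\mu)$. For $r_0\le r\le(1-\delta/4)n$, let $Y_r$ be the contour $d(x,0)=r$. The two measures have the same conditional law inside $Y_r$, so $H\le H_{Y_r}(\gamma|\mu)$.

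Apply (\ref{gap}) and (\ref{kl}), using $T_i(\sigma,\sigma')\le\varphi_{x_i}(\sigma)+\varphi_{x_i}(\sigma')$, and average over $r$. For large $n$ this gives
\[
H\le16\kappa\delta'n+Ck+\frac{Ck}{\delta n}\sum_{x\in\Lambda_n}\big[\gamma(\varphi_x)+\mu(\varphi_x)\big].
\]
By (\ref{avg}), $\limsup n^{-1}\E\max_\zeta H\le16\kappa\delta'+Ckb_k/\delta$. Let $k\to\infty$ and then $\delta'\to0$. We obtain $\E\max_\zeta H=o(n)$.

Now put $\psi(\sigma)=\|\gamma^\sigma_{\Lambda_{r_0-1}}-\mu\|_{\Lambda_{(1-\delta)n}}$. By (\ref{mix}), $\E\mu(\psi)\le Cn^2e^{-\delta n/2\xi}$. The variational inequality for relative entropy gives, for $t>0$,
\[
\|\gamma-\mu\|_{\Lambda_{(1-\delta)n}}\le\gamma(\psi)\le\frac{H+\ln\mu(e^{t\psi})}t\le\frac{H+e^t\mu(\psi)}t .
\]
Take $t=\delta n/4\xi$, maximize over $\zeta$, and average.
\end{proof}

\subsection{Boundary influence on a segment that touches the boundary}

For a fixed finite $V$, put $\omega(A)=\E\max_\zeta\|\gamma_V^\zeta-\mu\|_A$, with $\omega(\emptyset)=0$. Let $\partial W$ be the set of sites of $W$ that have a nearest neighbor outside $W$. The next lemma extends control from one region to another.

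\begin{lemma}\label{extend}
For every $\varepsilon>0$ there are cover parameters and constants $C,c>0$ with the following property. Suppose that $A,W\subset V$, that $Y$ and its covering boxes lie in $V\setminus A$, and that $\partial W\subset A\cup Y$. Then for $A'\subset W\setminus\partial W$,
\begin{equation}\label{ext}
\omega(A')\le\omega(A)+C\big[e^{\varepsilon|Y|}\,\E\,\mathcal C(A',\partial W)\big]^c .
\end{equation}
\end{lemma}

\begin{proof}
The variables $\max T_i$ in (\ref{renyi}) are independent, with means at most $T_\delta(k)$. By Lemma~\ref{square} we can choose $\delta$ and then $k$ so that $2\kappa\delta+e^\kappa T_\delta(k)\le\varepsilon$. Together with (\ref{gap}), this gives $\E\Xi\le Ce^{\theta\varepsilon|Y|}$.

Let $\gamma=\gamma_V^\zeta$ and $\varphi=\|\mu(\cdot\,|\sigma_{\partial W})-\mu\|_{A'}$. This function depends only on $\sigma_{A\cup Y}$, takes values in $[0,1]$, and has $\mu(\varphi)=\mathcal C(A',\partial W)$. The Markov property gives
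\[
\|\gamma-\mu\|_{A'}\le\gamma(\varphi)\le\|\gamma-\mu\|_A+\int\mu(d\sigma_A)\,\gamma(\varphi|\sigma_A).
\]
Apply (\ref{renyi}) to the two measures conditioned on $\sigma_A$. With $c=\theta/(1+\theta)$, H\"older's inequality yields
\[
\gamma(\varphi|\sigma_A)\le\Xi^{1-c}\mu(\varphi|\sigma_A)^c .
\]
Integrate over $\sigma_A$ using Jensen's inequality, and over $\eta$ using H\"older's inequality.
\end{proof}

\begin{lemma}\label{segment}
There is $c_0>0$ with the following property. For every $\delta\in(0,\frac12)$ and all large $n$, let $V=[1,n]\times[-\delta n,\delta n]$ and $I=[1,n]\times\{0\}$. Then, with probability at least $0.99$,
\begin{equation}\label{seg}
\max_{\zeta,\zeta'}\|\gamma_V^\zeta-\gamma_V^{\zeta'}\|_I\le1-c_0 .
\end{equation}
The same holds for vertical segments.
\end{lemma}

\begin{proof}
We approach the two ends of $I$ one scale at a time. Put $\rho(x)=\min(x_1,n+1-x_1)$. For $r$ a power of two, define
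\[
A_r=\{\rho\ge r,\ |x_2|\le\sqrt{r\rho}\},\qquad
W_r=A_r\cup\{r/4\le\rho<r,\ |x_2|\le r\}.
\]
Choose a power of two $r_*\in[\delta^2n/8,\delta^2n/4]$. For $r\le r_*$, these sets lie in $|x_2|\le\delta n/2$.

Let $x\in A_{r/2}$ have $\rho(x)=\rho$. A site $x'$ within distance $\sqrt{r\rho}/20$ of $x$ satisfies $\rho(x')\ge13\rho/14$ and $|x'_2|\le0.76\sqrt{r\rho}$, so it lies in $W_r$. By (\ref{mix}), for large $r$,
\begin{equation}\label{sum}
\E\,\mathcal C(A_{r/2},\partial W_r)\le C\sum_{\rho\ge r/2}\sqrt{r\rho}\;e^{-\sqrt{r\rho}/20\xi}\le Ce^{-r/60\xi}.
\end{equation}

The set $W_r$ consists of $A_r$ and two rectangles. Let $Y$ be the six sides of these rectangles that do not face $A_r$. Then $|Y|\le8r$ and $\partial W_r\subset A_r\cup Y$. Apply Lemma~\ref{extend} with $\varepsilon=1/(960\xi)$. Its geometric hypotheses hold once $r$ exceeds a constant $r_1$, and we get
\begin{equation}\label{rec}
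\omega(A_{r/2})\le\omega(A_r)+Ce^{-cr}\qquad(r_1\le r\le r_*).
\end{equation}
Here $r_1$, $C$ and $c$ do not depend on $\delta$ or $n$.

To start this recursion, take $A=\emptyset$ and the rectangle $W=\{\rho\ge r_*/4,\ |x_2|\le\delta n/2\}$, with $Y=\partial W$. It contains $W_{r_*}$, so (\ref{sum}) holds for it with $r=r_*$. Also $|Y|\le4n$. Lemma~\ref{extend} with $\varepsilon=\delta^2/(4000\xi)$ now gives $\omega(A_{r_*/2})\to0$ as $n\to\infty$.

Summing (\ref{rec}), we find a power of two $\ell$, independent of $\delta$, such that $\omega(A_\ell)\le1/400$ for all large $n$. By Markov's inequality, with probability at least $0.99$ any two boundary conditions give laws within distance $\frac12$ on $A_\ell$. Fewer than $2\ell$ sites of $I$ lie outside $A_\ell$. Finite energy therefore gives (\ref{seg}) with $c_0=\frac12e^{-2\kappa\ell}$.
\end{proof}

\subsection{The paramagnetic phase is open}

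We now prove part (i). The idea of making many attempts to decouple across a one-dimensional boundary comes from Martinelli, Olivieri and Schonmann~\cite{mos}; see also Refs.~\cite{berg,ott}. Those works assume that the influence of every boundary condition decays exponentially. Here Lemma~\ref{segment} supplies what is needed from a single state.

Fix an integer $j_0$. Let $L=2a+1$ be large, $Q=\Lambda_a$, and $b=\lfloor L/(j_0+1)\rfloor$. Consider the contours $d(x,0)=a+jb$ for $1\le j\le j_0$.

The eight neighbors of $Q$ cut each contour into twelve straight segments, where corner sites are assigned to the horizontal ones. The lengths of the segments lie between $b-1$ and $L$. Give each segment its rectangle from Lemma~\ref{segment}, with $\delta=1/(4j_0+4)$. The half-width is at most $b/3$, so each rectangle lies in the same square as its segment.

Call a contour good if (\ref{seg}) holds for all twelve rectangles. Each contour is good with probability at least $0.88$, and these events are independent.

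Take any frozen squares and two boundary conditions as in the definition of $\Theta_L$. Visit the contours from the outside inward. On each one, sample the unfrozen segments by optimal couplings, taking the horizontal segments first. With this order, the current rectangle never contains a site already sampled. The two conditional laws are then mixtures of the measures in (\ref{seg}).

On a good contour, the copies therefore agree everywhere with conditional probability at least $c_0^{12}$. Once that happens, we sample the interior identically. Hence, for large odd $L$,
\[
\E\Theta_L\le(1-0.88\,c_0^{12})^{j_0}.
\]
Since $c_0$ does not depend on $j_0$, we can make this smaller than $2^{-80}$. For fixed $L$, $\E\Theta_L$ is continuous in $\lambda$. Lemma~\ref{fs} thus applies in a neighborhood of $\lambda$, which proves (i).

\subsection{The correlation length diverges}

Let $\lambda_c$ be a boundary point of $\mathcal P$. Since $\mathcal P$ is open, $\xi(\lambda_c)=\infty$. Lemma~\ref{fs} then forces $\E\Theta_L\ge2^{-80}$ for all $L$.

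Suppose that $\lambda_n\to\lambda_c$, and that admissible states $\mu_n$ at $\lambda_n$ satisfy (\ref{mix}) with a common $\xi$. Let $F$ be an event depending on the spins in a finite set $A$.

By admissibility, resampling $\eta_e$ reweights $\mu_n$ by a function of two spins with values in $[e^{-2K},e^{2K}]$. If the endpoints of $e$ are outside $A$, this changes $\mu_n(F)$ by at most $C\,\mathcal C(A,e)$. The Efron-Stein inequality and (\ref{mix}) give, for large $r$,
\[
\E\big|\mu_n(F)-\E(\mu_n(F)|\eta_{\Lambda_r})\big|^2\le C\sum_{e\notin E(\Lambda_r)}\E\,\mathcal C(A,e).
\]
The right side tends to zero as $r\to\infty$, uniformly in $n$.

For fixed $r$, the conditional means are Lipschitz in $\eta_{\Lambda_r}$, uniformly in $n$, again by admissibility. By the Arzel\`a-Ascoli theorem, the sequence $\mu_n(F)$ is precompact in $L^2$. A diagonal subsequence converges almost surely for all local $F$.

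The limit is an admissible Gibbs state at $\lambda_c$, and it satisfies (\ref{mix}) by dominated convergence. This contradicts $\xi(\lambda_c)=\infty$, and the theorem is proved. \qed

\subsection{The exponent $\nu$}

Reference~\cite{bctk} extracts $\nu$ partly from the logarithmic derivative of the squared magnetization. For completeness we apply the argument of Ref.~\cite{ccfs} to this type of observable. The theorem does not depend on it.

Take (AT) on an $L\times L$ torus, with equally likely $\eta_e=\pm\frac12$ and $v_\pm=J\pm\Delta/2>0$. Let $M^2=\sum_\alpha(\sum_x\sigma_x^\alpha)^2$. Let $\phi(v)$ be $\langle M^2\rangle$ as a function of the two-spin coupling $v$ on one bond.

Write $Z^2\phi'$ as a sum over two replicas, and substitute $\sigma'=\sigma\vartheta$ as in Ref.~\cite{ginibre}. The result is a polynomial of degree at most $N$ in $\cosh2v$ and $\sinh2v$, with nonnegative coefficients. Hence $\phi'$ varies on $[v_-,v_+]$ by at most the factor $C_1=(e^{2\Delta}\sinh2v_+/\sinh2v_-)^N$, and
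\[
\phi'(v_\pm)\le C_1[\phi(v_+)-\phi(v_-)]/\Delta .
\]
Summing over bonds bounds $d\,\E\langle M^2\rangle/dJ$ by $(4C_1/\Delta)\,\E(\langle M^2\rangle\sum_e\eta_e)$. The Cauchy-Schwarz inequality then gives
\[
\frac{d}{dJ}\ln\E\langle M^2\rangle\le\frac{2\sqrt2\,C_1}{\Delta}\,L\,\frac{(\E\langle M^4\rangle)^{1/2}}{\E\langle M^2\rangle}.
\]
If finite-size scaling holds with a bounded magnetic cumulant, the left side grows as $L^{1/\nu}$, so $\nu\ge1$. Values near $0.7$ or $0.8$ can then only be effective exponents.

\section{Conclusion}\label{conclusion}

We have shown that (1) in two dimensions, exponential decay of correlations in the symmetric state implies uniqueness of the Gibbs measure and is stable under changes of the couplings; (2) the paramagnetic phase can end only where its correlation length diverges; and (3) at such a point the boundary influence $\E\Theta_L$ stays above a fixed constant on all scales. This proves emergent criticality for the Hamiltonian and disorder distribution simulated in Ref.~\cite{bctk}. It also proves this part of the Hui-Berker prediction for all models in the family (GD).

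The result has limits. The length $\xi$ measures all correlations between two regions, and it bounds both their amplitude and their range. We have not identified it with the decay length of a particular two-point function. We approach the transition only from the paramagnetic side, and we do not exclude an intermediate phase before magnetic order appears. Finally, the proof gives no rate of divergence, so the universality class of the three-color model remains open.

\end{document}
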